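\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{SDP}[theorem]{SDP}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
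\newcommand{\Cal}{\mathsf{Cal}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tnorm}[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\title{Sharp Threshold for Exact Recovery of Incoherent Low-Rank Matrices\\ from Random and Semi-random Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding a matrix of smallest rank that agrees with a given set of entries is NP-hard. The standard relaxation of this problem is an SDP that minimizes the nuclear norm.

We study the usual model of instances. An arbitrary $n\times m$ matrix ($n\ge m$) of rank at most $r$ and incoherence $\mu$ is fixed, and each entry is revealed with probability $p$. Cand\`es and Tao showed that $\Omega(\mu rn\log n)$ entries are necessary, and a long line of work has recently matched this bound up to a constant factor.

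Our main result locates the threshold exactly, for all values of the parameters. It is
\[
p^\star=1-(nr)^{-\mu r/m},
\]
which amounts to $(1+o(1))\,\mu rn\log(nr)$ entries when $p^\star=o(1)$. For every fixed $\eps>0$ and $p\ge(1+\eps)p^\star$, nuclear norm minimization recovers the matrix with high probability, even if a monotone adversary reveals further entries. The proof builds a dual solution by calibrating the singular vectors of the hidden matrix to be exact singular vectors of the dual matrix, an idea that Kumar, Louis and Paul introduced for planted bipartite graphs.

For $p\le(1-\eps)p^\star$, we show that every algorithm fails with high probability on some matrix of the class. So, in the worst case over incoherent matrices, the convex relaxation attains the information-theoretic limit with the optimal leading constant.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

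In the matrix completion problem, we see the entries of a low-rank matrix $M$ on a set $\Omega$ of positions and must fill in the others. The problem arises in collaborative filtering, structure from motion and sensor localization; see \cite{CR09,CT10}. In the worst case, finding a completion of minimum rank is NP-hard \cite{Pee96}.

The work \cite{CR09} showed that the problem becomes tractable when $\Omega$ is random and the singular vectors of $M$ are spread out. In that case $M$ is the completion of smallest nuclear norm, which a semidefinite program can find. Their assumptions have become the standard model for the problem.

\begin{definition}[Incoherent matrices]
Let $n\ge m$ and $r$ be positive integers and let $1\le\mu\le m/r$. The class $\cM(n,m,r,\mu)$ consists of the matrices $M\in\R^{n\times m}$ of rank at most $r$ whose compact singular value decomposition $M=U\Sigma V^T$ satisfies
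\[
\norm{U^Te_i}^2\le\frac{\mu r}{n}\quad\forall i\in[n],\qquad\qquad
\norm{V^Te_j}^2\le\frac{\mu r}{m}\quad\forall j\in[m].
\]
\end{definition}

\begin{definition}[Random model]\label{def:random}
An instance with parameters $n,m,r,\mu,p$ is produced in three steps.
\begin{enumerate}
\item An arbitrary matrix $M\in\cM(n,m,r,\mu)$ is fixed.
\item Each position of $[n]\times[m]$ is put in $\Omega$ independently with probability $p$.
\item The algorithm receives $\Omega$ and the entries $M_{ij}$ for $(i,j)\in\Omega$.
\end{enumerate}
\end{definition}

The work \cite{CT10} asks how many entries are needed for recovery by any method, and how close convex relaxation comes to that number. For square matrices, it shows that failure probability below $\delta$ requires
\begin{equation}\label{eq:CT}
-\log(1-p)\ \ge\ \frac{\mu r}{n}\log\frac{n}{2\delta}.
\end{equation}
For small $p$ this means about $\mu rn\log n$ entries. The upper bound was improved over many years \cite{CR09,CT10,Gro11,Rec11,Che15,DC20}, and the recent works \cite{Har26,YCT+26} reach $O(\mu rn\log n)$.

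These results answer the question up to a constant factor. They leave open whether \eqref{eq:CT} is the true limit, and whether the relaxation needs a constant factor more entries than an algorithm with unlimited time. The analogous questions have been resolved for exact recovery in the Stochastic Block Model with two equal communities \cite{ABH16,HWX16}. We resolve them for matrix completion.

\subsection{Our models and results}

Our upper bound also holds when an adversary may reveal extra entries, as in \cite{CG18}.

\begin{definition}[Semi-random model]\label{def:semi}
The matrix $M$ and the set $\Omega$ are chosen as in Definition~\ref{def:random}. A \emph{monotone adversary} who knows both then picks any $\Omega'\supseteq\Omega$. The algorithm receives $\Omega'$ and the entries of $M$ on $\Omega'$.
\end{definition}

Both of our results are stated in terms of
\begin{equation}\label{eq:pstar}
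p^\star=1-(nr)^{-\mu r/m}.
\end{equation}

\begin{theorem}[Informal version of Theorem~\ref{thm:upper}]\label{thm:upper-informal}
Fix $\eps>0$. If $p\ge(1+\eps)p^\star$, then nuclear norm minimization recovers $M$ exactly from an instance of Definition~\ref{def:semi}, with high probability.
\end{theorem}

\begin{theorem}[Informal version of Theorem~\ref{thm:lower}]\label{thm:lower-informal}
Fix $\eps>0$. If $p\le(1-\eps)p^\star$, then every algorithm, efficient or not, fails with high probability for some choice of $M$ in Definition~\ref{def:random}.
\end{theorem}

There is no assumption on the singular values, on the aspect ratio, or on the growth of $r$ and $\mu$. The threshold is a worst-case one, and particular matrices in the class can be easier. Most of the paper is devoted to Theorem~\ref{thm:upper-informal}. Section~\ref{sec:overview} outlines the argument and Section~\ref{sec:upper} proves it.

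\begin{observation}
(i) If $\mu r\log n=o(m)$, the expected number of entries at the threshold is $(1+o(1))\,\mu rn\log(nr)$. (ii) If moreover $m=n$ and $r=n^{a+o(1)}$, this exceeds the bound \eqref{eq:CT} by the factor $1+a$. So, in this regime, \eqref{eq:CT} has the right constant exactly when $r=n^{o(1)}$. (iii) Constant sampling rates are covered too. For example, if $m=n$, $\mu=1$ and $r\sim\kappa n/\log n$, then $p^\star\to1-e^{-2\kappa}$.
\end{observation}

\subsection{Related Work}

\paragraph{Nuclear norm minimization.}
For square matrices, the work \cite{CR09} proved recovery from $O(\mu rn^{6/5}\log n)$ entries when the rank is small. The work \cite{CT10} obtained $nr\,\mathrm{polylog}(n)$ under a stronger incoherence condition. The golfing scheme of \cite{Gro11}, also used in \cite{Rec11}, reduced the polylogarithm to $\log^2n$, under an additional bound on the entries of $UV^T$. The work \cite{Che15} removed that assumption by tracking row and column norms, and obtained $O(\mu rn\log^2n)$. Our norm \eqref{eq:tnorm} follows this idea. The work \cite{DC20} proved $O(\mu rn\log n\log(2\mu r))$ by a leave-one-out analysis.

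The closest results to ours are \cite{Har26,YCT+26}, which show that $O(\mu rn\log n)$ entries suffice. The work \cite{Har26} also adapts the argument of \cite{CT10} to get a lower bound of the same order against all randomized estimators. We do not use these two results. Since $p^\star\le2\mu r\log n/m$, Theorem~\ref{thm:upper-informal} gives in particular that $(2+\eps)\mu rn\log n$ entries always suffice.

\paragraph{Semi-random models and calibration.}
Monotone adversaries were studied for graph problems in \cite{FK01}. For matrix completion, the work \cite{CG18} shows that they can defeat standard non-convex methods, while the SDP is unaffected.

Our starting point is the work \cite{KLP22} on recovering a planted bipartite graph. It requires the low eigenvectors of the planted graph to be exact eigenvectors of the dual matrix. This requirement splits into one linear system for each vertex outside the planted set, and the coefficients of each system are a random sample of the spectral embedding vectors. Near-isotropy of the sample, together with Farkas' Lemma, gives a solution of small norm. We use both parts of this idea: the systems for single vertices in Section~\ref{sec:local}, and the theorem of alternatives in Section~\ref{sec:global}. The new difficulty is that the systems for rows and the systems for columns share their variables.

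\paragraph{Other ideas that we use.}
Lemma~\ref{lem:reweight} is a variant of the coherence-reducing reweighting of \cite{CLM+15}. Our version is monotone, and its cost is proportional to the number of deleted rows. Uniform sampling bounds over nuclear-norm and max-norm balls go back to \cite{SS05}, and entrywise nets at several scales appear in \cite{SST10,HR16}. Lemma~\ref{lem:selfnorm} uses the method of mixtures \cite{PKL04,APS11}. Splitting the randomness between a global step and a local correction is familiar from \cite{ABH16}. Our lower bound is a coupon collector argument like that of \cite{CT10}, on an instance with $\Theta(nr)$ coupons in place of $n$.

\subsection{Preliminaries}

\subsubsection{Notation}
Logarithms are natural and $\ell=\log n$. We write $\norm{X}$, $\norm{X}_F$, $\norm{X}_*$ and $\norm{X}_\infty$ for the spectral, Frobenius, nuclear and entrywise maximum norms. The $i$th row of $X$, viewed as a column vector, is $X_i$, and $\norm{X}_{2,\infty}=\max_i\norm{X_i}$. The identity is $\Id$, while $I$ and $J$ denote sets of rows and columns.

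A \emph{sample of rate $p$} is a set $\Omega$ that contains each position independently with probability $p$. We let $\delta_{ij}$ be the indicator of $(i,j)\in\Omega$ and put $\eta_{ij}=\delta_{ij}/p-1$. The operator $\cP_\Omega$ sets the entries outside $\Omega$ to zero, and
\[
\cR_\Omega=\frac1p\cP_\Omega,\qquad\qquad \norm{X}_\Omega^2=\frac1p\sum_{(i,j)\in\Omega}X_{ij}^2 .
\]
Appendix~\ref{app:conc} states the concentration inequalities that we use.

\subsubsection{SDP Relaxation}
Minimizing $\norm{X}_*$ over the completions $X$ is equivalent to the first program below.

\medskip
\noindent\fbox{\begin{minipage}[t]{0.46\linewidth}
\begin{SDP}[Primal]\label{sdp:primal}
\[\min\ \tfrac12(\tr W_1+\tr W_2)\]
subject to $X_{ij}=M_{ij}$ for $(i,j)\in\Omega$ and
\[\begin{bmatrix}W_1&X\\X^T&W_2\end{bmatrix}\succeq0 .\]
\end{SDP}
\end{minipage}\hspace{0.04\linewidth}
\begin{minipage}[t]{0.46\linewidth}
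\begin{SDP}[Dual]\label{sdp:dual}
\[\max\ \ip{M,Y}\]
subject to $Y_{ij}=0$ for $(i,j)\notin\Omega$ and
\[\begin{bmatrix}\Id&-Y\\-Y^T&\Id\end{bmatrix}\succeq0 .\]
\end{SDP}
\end{minipage}}
\medskip

The intended solution is $X=M$. Complementary slackness requires that the columns of $\left[\begin{smallmatrix}U\\V\end{smallmatrix}\right]$ be eigenvectors of the dual matrix with eigenvalue $0$, that is,
\begin{equation}\label{eq:calibration}
YV=U,\qquad\qquad Y^TU=V .
\end{equation}

\subsubsection{Spectral embedding vectors}
We will pad $M$ with zero columns, so all matrices to be completed are $n\times n$ until Section~\ref{sec:lower}.

\begin{definition}[Frames]
A \emph{$\theta$-frame} is a matrix $U$ with $n$ rows and at most $r$ columns such that $U^TU=\Id$ and $\norm{U}_{2,\infty}^2\le\theta$. Its rows $u_1,\dots,u_n$ are its \emph{spectral embedding vectors}.
\end{definition}

These vectors are isotropic: $\sum_iu_iu_i^T=\Id$. Let $U,V$ be $\theta$-frames, possibly with different numbers of columns. Their \emph{tangent space} $T=T(U,V)$ is the set of matrices $XV^T+UB^T$. The orthogonal projection onto its complement is $\cP_{T^\perp}X=(\Id-UU^T)X(\Id-VV^T)$. Thus $\cP_TX=0$ if and only if $XV=0$ and $X^TU=0$, and \eqref{eq:calibration} says that $\cP_TY=UV^T$.

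\begin{fact}[{\cite[Lemma 3.1]{CR09}}]\label{fact:opt}
Let $M=U\Sigma V^T$. Suppose that $\cP_\Omega$ is injective on $T$, and that some $Y$ supported on $\Omega$ satisfies $\cP_TY=UV^T$ and $\norm{Y-UV^T}<1$. Then $M$ is the unique completion of minimum nuclear norm.
\end{fact}

The short proof is in Appendix~\ref{app:opt}. We measure elements of $T$ by
\begin{equation}\label{eq:tnorm}
\tnorm{Z}=\max\Big\{\norm{Z},\ \theta^{-1/2}\norm{Z}_{2,\infty},\ \theta^{-1/2}\norm{Z^T}_{2,\infty}\Big\}.
\end{equation}
Note that $\tnorm{UV^T}\le1$. For $Z\in T$ we have $Z=UU^TZ+ZVV^T-UU^TZVV^T$. Cauchy--Schwarz, applied to each term, gives
\begin{equation}\label{eq:entry}
\norm{Z}_\infty\le3\theta\,\tnorm{Z}.
\end{equation}

\subsubsection{Threshold rank of the sampling operator}
Let $t_{ij}=\cP_T(e_ie_j^T)$, viewed as a vector in the Euclidean space $T$. Then $\norm{t_{ij}}^2\le\norm{u_i}^2+\norm{v_j}^2\le2\theta$, and $\sum_{ij}t_{ij}t_{ij}^T$ is the identity on $T$. The \emph{sampling operator} on $T$ is
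\[
\cG=\frac1p\sum_{i,j}\delta_{ij}t_{ij}t_{ij}^T,\qquad\text{so that}\qquad\ip{Z,\cG Z}=\norm{Z}_\Omega^2 .
\]
Its \emph{threshold rank} $\rank_{<c}(\cG)$ is the number of its eigenvalues below $c$.

\subsection{Proof Overview}\label{sec:overview}
Let $\theta=\mu r/m$. In this overview we take $p$ to be small, so that $p\approx(1+\eps)\theta\log(nr)$.

\subsubsection{Where the threshold comes from}
Row $i$ of the first equation in \eqref{eq:calibration} reads $\sum_{j:(i,j)\in\Omega}Y_{ij}v_j=u_i$. It is solvable for every right-hand side only if the sampled vectors $v_j$ span the whole space. A direction may be carried by only $1/\theta$ of the vectors $v_j$, and then a row misses it with probability $(1-p)^{1/\theta}$. There are $n$ rows and $r$ directions, and $nr(1-p)^{1/\theta}=1$ exactly at $p=p^\star$.

\subsubsection{Traditional SDP Analysis}
The golfing scheme splits $\Omega$ into independent batches, and uses each batch to shrink the error in \eqref{eq:calibration}. Near $p^\star$ this meets two obstacles. First, the worst rows need almost all of their samples just to span, so only an $\eps$ fraction of $\Omega$ is available for other batches. Second, the standard way to remove the last error needs it to be smaller by a power of $\mu r$. When $\mu r=n^{\Omega(1)}$, the usual estimates for fresh batches do not give such a gain from an $\eps$ fraction of $\Omega$.

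\subsubsection{Calibrating the singular vectors}
We consider the more general system $\cP_TY=Z$, where $Z\in T$ and $\tnorm{Z}\le1$. One golfing step with a small batch shrinks the error by $\ell^{-1/4}$, except on a sparse random set $I$ of rows and a similar set $J$ of columns. We calibrate these rows and columns \emph{exactly}, by solving their own linear systems with the main batch.

After this they can be deleted. What remains is a system of the same form on $I^c\times J^c$. Its right-hand side is smaller by $\ell^{-1/4}$, its coherence is almost unchanged, and the main batch on $I^c\times J^c$ has not been looked at. A constant number of rounds therefore gains any fixed power of $\ell$, at the cost of an arbitrarily small fraction of the sample.

\subsubsection{Setting the remaining dual variables}
It is now enough to solve $\cP_TY=Z$ with $\norm{Y}\le\mathrm{polylog}(n)$. After one more golfing step, the right-hand side is a random matrix $E$ that is independent of the main batch. By a theorem of alternatives, we need to bound $\ip{E,D}$ over all $D$ that vanish on the main batch and have $\norm{\cP_{T^\perp}D}_*\le1$.

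We show that, for each $s$, about $s$ bits determine such a $D$ up to Frobenius error about $1/\sqrt{ps}$, outside $O(s)$ rows and columns. To do this, we delete the heaviest rows and columns of $\cP_{T^\perp}D$ and reweight a few others to restore incoherence. The new tangent space depends on $D$, so its sampling operator need not be invertible. However, its threshold rank is at most $s\ell^2$, with a failure probability small enough for a union bound. We simply record the component of $D$ along the low eigenvectors. Chaining over the scales $s$ then bounds $\ip{E,D}$.

\section{Exact recovery above the threshold using SDP}\label{sec:upper}

\begin{theorem}[Formal version of Theorem~\ref{thm:upper-informal}]\label{thm:upper}
For every $\eps\in(0,1]$ there are $C,c>0$ with the following property. Let $M\in\cM(n,m,r,\mu)$, and let $\Omega$ be a sample of rate $p$, where $(1+\eps)p^\star\le p\le1$. Then with probability at least $1-Cn^{-c}$, for every $\Omega'\supseteq\Omega$, the matrix $M$ is the unique minimizer of $\norm{X}_*$ subject to $\cP_{\Omega'}X=\cP_{\Omega'}M$.
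\end{theorem}

The constant $C$ from our proof is very large, so the statement should be read as an asymptotic one. In this section $C,c>0$ depend only on $\eps$ and may change from line to line. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. \emph{With high probability} (w.h.p.) means with probability at least $1-Cn^{-c}$. We may always assume that $n$ is large in terms of $\eps$.

Let $h(p)=-\log(1-p)$. The union of independent samples of rates $p_0$ and $q$ is a sample whose rate $p$ satisfies $h(p)=h(p_0)+h(q)$.

\begin{definition}[Admissible parameters]
Let $r\le n$. The pair $(\theta,p)$ is \emph{$\eps$-admissible} if
\[
\frac1n\le\theta\le\frac1{\eps\ell}\qquad\text{and}\qquad(1+\eps)\,\theta\log(nr)\le h(p)\le4\theta\ell .
\]
\end{definition}

\begin{observation}\label{obs:adm}
Let $(\theta,p)$ be $\eps$-admissible.
\begin{enumerate}
\item[(a)] We have $h(p)\le4/\eps$, and hence $p\asymp\theta\ell$.
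\item[(b)] The pair $((1+\eps/3)\theta,p)$ is $\eps/2$-admissible. So is $(\theta,(1-\xi)p)$, if $\xi\ge0$ is small in terms of $\eps$.
\item[(c)] A sample of rate $p$ is the union of two independent samples: a \emph{main batch} $\Omega_0$ of rate $p_0$, where $(\theta,p_0)$ is $\eps/2$-admissible, and a \emph{small batch} $\Omega_1$ of rate $q\asymp\theta\ell$.
\end{enumerate}
\end{observation}

For (b), use $(1+\eps/2)(1+\eps/3)\le1+\eps$ and $h((1-\xi)p)\ge h(p)-\xi p/(1-p)\ge(1-\xi e^{4/\eps})h(p)$. For (c), take $h(q)=\eps\theta\ell/2$.

\medskip
\noindent\textbf{Standing assumptions.} In Sections~\ref{sec:dual}--\ref{sec:global}, the pair $(\theta,p)$ is $\eps$-admissible, $\Omega$ is a sample of rate $p$, and $U,V$ are fixed $\theta$-frames with tangent space $T$.

\subsection{Constructing an optimal dual}\label{sec:dual}

For a real number $a$, let $\Cal(a)$ denote the following statement.
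\begin{quote}
For every $\eps\in(0,1]$, under the standing assumptions, and for every fixed $Z\in T$ with $\tnorm{Z}\le1$, w.h.p.\ there is a matrix $Y$ supported on $\Omega$ with $\cP_TY=Z$ and $\norm{Y-Z}\lesssim\ell^{a}$.
\end{quote}
The dual solution comes from two propositions, proved in Sections~\ref{sec:local} and~\ref{sec:global}.

\begin{proposition}\label{prop:boost}
For every $a\ge0$, $\Cal(a)$ implies $\Cal(a-1/4)$.
\end{proposition}

\begin{proposition}\label{prop:base}
$\Cal(6)$ holds.
\end{proposition}

Starting from Proposition~\ref{prop:base} and applying Proposition~\ref{prop:boost} twenty-five times, we get the following.

\begin{corollary}\label{cor:cal}
$\Cal(-1/4)$ holds.
\end{corollary}

We begin with three lemmas. The first is the only place where the exact value of the threshold enters.

\begin{lemma}\label{lem:tail}
Let $N_1,\dots,N_n$ be independent random symmetric $d\times d$ matrices with $0\preceq N_i\preceq\Id$ and $\E N_i\succeq p\,\Id$. There is $c=c(\eps)>0$ such that
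\[
\Pr\Big[\lambda_{\min}\Big(\sum_iN_i\otimes u_iu_i^T\Big)\le c\,\theta\ell\Big]\le d\,n^{-1-\eps/2}.
\]
\end{lemma}

\begin{proof}
Fix $t>0$, and let $\phi=1-p+pe^{-t}$ and $\alpha_i=\norm{u_i}^2/\theta\le1$. Convexity of the exponential, followed by concavity of $x\mapsto x^{\alpha_i}$, gives
\[
\E e^{-t\alpha_iN_i}\preceq\Id-(1-e^{-t\alpha_i})\E N_i\preceq(1-p+pe^{-t\alpha_i})\Id\preceq\phi^{\alpha_i}\Id .
\]
Hence, for $u_i\ne0$,
\[
\log\E\exp\Big(-\frac t\theta N_i\otimes u_iu_i^T\Big)
=\big(\log\E e^{-t\alpha_iN_i}\big)\otimes\frac{u_iu_i^T}{\norm{u_i}^2}
\preceq\frac{\log\phi}{\theta}\,\Id\otimes u_iu_i^T .
\]
The right-hand sides add up to $\theta^{-1}(\log\phi)\Id$. By Fact~\ref{fact:tropp}(a) and Markov's inequality, the probability in the lemma is at most $dr\,e^{tc\ell}\phi^{1/\theta}$. Also,
\[
\log\phi\le-h(p)+\frac{pe^{-t}}{1-p}\le-h(p)\big(1-e^{4/\eps-t}\big).
\]
Choose $t=t(\eps)$ with $(1+\eps)(1-e^{4/\eps-t})\ge1+3\eps/4$, and let $c=\eps/(4t)$. The bound is then at most $dr\,n^{\eps/4}(nr)^{-1-3\eps/4}\le d\,n^{-1-\eps/2}$.
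\end{proof}

Next we prove injectivity on $T$. A direct matrix Chernoff bound for $\cG$ loses a factor $2$ in $p$, because $\norm{t_{ij}}^2$ can be close to $2\theta$. We avoid this loss by first eliminating the variables of each row.

\begin{lemma}\label{lem:inj}
W.h.p.\ $\norm{Z}_\Omega\asymp\norm{Z}_F$ for all $Z\in T$. The upper bound $\norm{Z}_\Omega\lesssim\norm{Z}_F$ needs only $p\gtrsim\theta\ell$.
\end{lemma}

\begin{proof}
The upper bound is Fact~\ref{fact:tropp}(b) applied to $\cG$, with $\nu=1$, $b=2\theta/p\lesssim1/\ell$ and $x$ a large constant.

For the lower bound, write $Z=XV^T+UB^T$ with $V^TB=0$, so that $\norm{Z}_F^2=\norm{X}_F^2+\norm{B}_F^2$. Apply Lemma~\ref{lem:tail} to the frame $V$ with $d=1$, once for each row. W.h.p.\ $\sum_j\delta_{ij}v_jv_j^T\succeq c\theta\ell\,\Id$ for all $i$, and then $\norm{XV^T}_\Omega\gtrsim\norm{X}_F$ for all $X$.

Let $\kappa>0$ be a constant chosen below, and let $\Delta_i=\diag(\delta_{i1},\dots,\delta_{in})$. Define a symmetric operator $N_i$ on $\{y\in\R^n:V^Ty=0\}$ by
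\begin{align*}
y^TN_iy&=\min_x\big\{\norm{\Delta_i(y+Vx)}^2+\kappa p\norm{x}^2\big\}\\
&=\norm{\Delta_iy}^2-y^T\Delta_iV\big(V^T\Delta_iV+\kappa p\,\Id\big)^{-1}V^T\Delta_iy .
\end{align*}
These operators are independent, and $0\preceq N_i\preceq\Id$. Since $V^Ty=0$, we have $\E\norm{V^T\Delta_iy}^2\le p\theta\norm{y}^2$. Therefore $\E N_i\succeq(p-\theta/\kappa)\Id$. As $\theta/p\lesssim1/\ell$, the pair $(\theta,p-\theta/\kappa)$ is $\eps/2$-admissible for large $n$. Row $i$ of $Z$ is $Bu_i+VX_i$, so Lemma~\ref{lem:tail} with $d\le n$ shows that w.h.p., for all $Z\in T$,
\[
p\norm{Z}_\Omega^2+\kappa p\norm{X}_F^2\ \ge\ \sum_i(Bu_i)^TN_i(Bu_i)\ \ge\ c\,\theta\ell\,\norm{B}_F^2 .
\]
Combining these bounds, there are $c_1,C_1>0$ that do not depend on $\kappa$ such that
\[
c_1\norm{B}_F\le\norm{Z}_\Omega+\sqrt\kappa\,\norm{X}_F,\qquad
c_1\norm{X}_F\le\norm{XV^T}_\Omega\le\norm{Z}_\Omega+C_1\norm{B}_F .
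\]
The choice $\sqrt\kappa=c_1^2/(2C_1)$ gives $\norm{X}_F+\norm{B}_F\lesssim\norm{Z}_\Omega$.
\end{proof}

The third lemma describes the error left by one golfing step with the small batch.

\begin{lemma}\label{lem:golf}
Fix $Z\in T$ with $\tnorm{Z}\le1$. Let $\Omega_1$ be a sample of rate $q\asymp\theta\ell$, and let $N=Z-\cR_{\Omega_1}Z$. Put $a_i=(NV)_i$ and $I=\{i:\norm{a_i}>\ell^{-1/4}\sqrt\theta\}$.
\begin{enumerate}
\item[(a)] W.h.p.\ $\norm{N}\lesssim\ell^{-1/2}$, $\ \norm{NV}_{2,\infty}\lesssim\sqrt\theta$, and $\ \norm{\sum_{i\in I}u_iu_i^T}\le\ell^{-1/4}$.
\item[(b)] $\sum_i\E\big[\one_{i\in I}\,a_ia_i^T\big]\preceq e^{-c\sqrt\ell}\,\Id$.
\end{enumerate}
The same holds with rows and columns exchanged.
\end{lemma}

\begin{proof}
Here $\delta_{ij}$ and $\eta_{ij}$ refer to $\Omega_1$. The entries $N_{ij}=-\eta_{ij}Z_{ij}$ are independent and centered. By \eqref{eq:entry} they are bounded by $3\theta/q\lesssim1/\ell$, and the variances in each row and column add up to at most $\theta/q\lesssim1/\ell$. Fact~\ref{fact:bvh} gives the bound on $\norm{N}$.

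The vector $a_i=-\sum_j\eta_{ij}Z_{ij}v_j$ depends only on row $i$ of $\Omega_1$. Its summands have norm $\lesssim\sqrt\theta/\ell$ and total variance $\lesssim\theta/\ell$. By Fact~\ref{fact:pinelis},
\[
\Pr\big[\norm{a_i}\ge x\sqrt\theta\,\big]\le2\exp\big(-c\ell\min\{x,x^2\}\big).
\]
Taking $x$ to be a large constant gives the second claim of (a). Now take $x=\ell^{-1/4}/2$. Changing two of the $\delta_{ij}$ moves $a_i$ by $O(\sqrt\theta/\ell)$. So there is $\tau_0=2e^{-c\sqrt\ell}$ such that, for all $i,j,j'$ (possibly with $j=j'$),
\begin{equation}\label{eq:rare}
\Pr[i\in I]\le\tau_0,\qquad\qquad\Pr[i\in I\mid\delta_{ij}=\delta_{ij'}=1]\le\tau_0 .
\end{equation}
By Fact~\ref{fact:tropp}(b) with $\nu=\tau_0$ and $b=\theta\le1/(\eps\ell)$, the third claim fails with probability at most $n\exp(-c\ell^{5/4})$.

For (b), fix a unit vector $\xi$ and a row $i$. Put $z_j=Z_{ij}\ip{v_j,\xi}$ and $\sigma_i^2=\sum_jz_j^2/q$, and assume $\sigma_i>0$. Let $H=\{j:|z_j|>q\sigma_i\}$, so that $\sum_{j\in H}|z_j|\le\sigma_i$. Then
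\[
|\ip{a_i,\xi}|\le|S_1|+S_2+\sigma_i,\qquad S_1=\sum_{j\notin H}\eta_{ij}z_j,\qquad S_2=\frac1q\sum_{j\in H}\delta_{ij}|z_j| .
\]
The summands of $S_1$ are bounded by $\sigma_i$ and have total variance at most $\sigma_i^2$. Hence $\E S_1^4\le4\sigma_i^4$, and $\E[\one_{i\in I}S_1^2]\le2\sigma_i^2\sqrt{\tau_0}$. Expanding $S_2^2$ and using \eqref{eq:rare} gives $\E[\one_{i\in I}S_2^2]\le\tau_0\E S_2^2\le2\tau_0\sigma_i^2$. Thus $\E[\one_{i\in I}\ip{a_i,\xi}^2]\lesssim\sqrt{\tau_0}\,\sigma_i^2$. Finally,
\[
\sum_i\sigma_i^2=\frac1q\sum_j\ip{v_j,\xi}^2\sum_iZ_{ij}^2\le\frac\theta q\le1 .\qedhere
\]
\end{proof}

\subsection{Setting dual variables one row at a time}\label{sec:local}

Let $J$ be a set of forbidden columns and let $V_0$ be $V$ with the rows indexed by $J$ set to zero. Given target vectors $z_1,\dots,z_n$, we want a matrix $Y$, supported on $\Omega$ and zero on the columns $J$, with $(YV)_i=z_i$ for all $i$. In each row we take the solution of least norm. With $\Delta_i=\diag(\delta_{i1},\dots,\delta_{in})$, define
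\begin{equation}\label{eq:rowcal}
G_i=\frac1pV_0^T\Delta_iV_0,\qquad
\Phi_i=\begin{cases}p^{-1}\Delta_iV_0G_i^{-1}&\text{if }G_i\succeq c_2\Id,\\0&\text{otherwise,}\end{cases}
\qquad Y_i=\Phi_iz_i,
\end{equation}
where $c_2=c_2(\eps)>0$ is small. Row $i$ of $Y$ depends only on $z_i$ and on $(\delta_{ij})_{j\notin J}$, and it vanishes if $z_i=0$. The next lemma bounds the norm of $Y$ and its effect on the equations for the columns.

\begin{lemma}\label{lem:rowcal}
Let $J$ be fixed, with $\norm{\sum_{j\in J}v_jv_j^T}\le\ell^{-1/4}$. Let $z_1,\dots,z_n$ be independent random vectors, independent of $\Omega$, such that
\[
\norm{z_i}\le\alpha\sqrt\theta\quad\forall i,\qquad\qquad\sum_i\E z_iz_i^T\preceq\alpha^2\tau\,\Id,
\]
where $\alpha>0$ and $0<\tau\le1$. Put $L=\log(e/\tau)$. Then w.h.p.\ the matrix $Y$ of \eqref{eq:rowcal} satisfies $(YV)_i=z_i$ for all $i$, and
\[
\norm{Y}\lesssim\frac{\alpha}{\sqrt L},\qquad\qquad\norm{Y^TU}_{2,\infty}\lesssim\frac{\alpha\sqrt\theta}{\sqrt L}.
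\]
\end{lemma}

\begin{proof}
By scaling, assume $\alpha=1$. The matrix $V_0(V_0^TV_0)^{-1/2}$ is a $(1+\eps/3)\theta$-frame. By Observation~\ref{obs:adm}(b) and Lemma~\ref{lem:tail} with $d=1$, w.h.p.\ $G_i\succeq c_2\Id$ for all $i$. On this event $(YV)_i=z_i$ for all $i$. The remaining estimates do not condition on this event.

The rows $Y_i$ are independent, and $\norm{Y_i}^2\le\theta/(c_2p)\lesssim1/\ell$. The $\Phi_i$ are identically distributed and independent of the $z_i$, so
\[
\sum_i\E Y_iY_i^T=\E\Big[\Phi_1\Big(\sum_i\E z_iz_i^T\Big)\Phi_1^T\Big]
\preceq\frac{\tau}{c_2^2p^2}\,\E\big[\Delta_1V_0V_0^T\Delta_1\big]
\preceq\frac{\tau}{c_2^2}\Big(1+\frac\theta p\Big)\Id .
\]
Apply Fact~\ref{fact:tropp}(b) to $Y^TY=\sum_iY_iY_i^T$ with $\nu=C_1\tau$, $b=C_1/\ell$ and $x=C_2/L$. Since $\tau L\le e^{1-L/2}$, we have $e\nu/x\le e^{-L/2}$ when $C_2\ge e^2C_1$. Hence
\[
\Pr\big[\norm{Y}^2\ge C_2/L\big]\le n\exp\big(-C_2\ell/(2C_1)\big),
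\]
which proves the first bound if $C_2$ is large.

Let $\varphi_{ij}$ be row $j$ of $\Phi_i$. Then $\norm{\varphi_{ij}}\le\delta_{ij}\sqrt\theta/(c_2p)$, and
\[
(Y^TU)_j=\sum_i\ip{\varphi_{ij},z_i}\,u_i
\]
is a sum of independent vectors. Since $\norm{U}\le1$, the squared norm of its mean is at most
\[
\sum_i\ip{\E\varphi_{1j},\E z_i}^2\le\tau\norm{\E\varphi_{1j}}^2\lesssim\tau\theta\lesssim\theta/L .
\]
Each summand has norm $\lesssim\theta^{3/2}/p\lesssim\sqrt\theta/\ell$, and the total variance is at most $\theta\tau\,\E\norm{\varphi_{1j}}^2\lesssim\theta\tau/\ell$. Apply the second bound of Fact~\ref{fact:pinelis} to the centered sum, with $b=C_1\sqrt\theta/\ell$, $\sigma^2=C_1\theta\tau/\ell$ and $x=C_2\sqrt\theta/L$. As before, $e\sigma^2/(bx)\le e^{-L/2}$ for large $C_2$, so the deviation exceeds $x$ with probability at most $2\exp(-C_2\ell/(2C_1))$. A union bound over $j$ completes the proof.
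\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boost}]
Split $\Omega=\Omega_0\cup\Omega_1$ as in Observation~\ref{obs:adm}(c). Let $N$, $a_i$ and $I$ be as in Lemma~\ref{lem:golf}, and let $J$ be the corresponding set of columns. All of these depend only on $\Omega_1$. Every use of Lemma~\ref{lem:rowcal} below is with the main batch $\Omega_0$.

\medskip\noindent\emph{First pass.}
Let $z_i=a_i$ if $i\in I$ and $\norm{a_i}\le C\sqrt\theta$, where $C\ge1$ is the constant from Lemma~\ref{lem:golf}(a). Let $z_i=0$ otherwise. By Lemma~\ref{lem:golf}(b), Lemma~\ref{lem:rowcal} applies with no forbidden columns, $\alpha=C$ and $L\gtrsim\sqrt\ell$. It gives a matrix $Y^{(1)}$, supported on the rows $I$, such that w.h.p.
\begin{equation}\label{eq:pass1}
(Y^{(1)}V)_i=(NV)_i\quad\forall i\in I,\qquad
\norm{Y^{(1)}}\lesssim\ell^{-1/4},\qquad
\norm{(Y^{(1)})^TU}_{2,\infty}\lesssim\ell^{-1/4}\sqrt\theta .
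\end{equation}
The transposed construction gives $Y^{(2)}$, supported on the columns $J$, with the transposed guarantees. We do not need $Y^{(1)}$ and $Y^{(2)}$ to be independent.

\medskip\noindent\emph{Second pass.}
The matrix $Y^{(2)}$ disturbs the equations of the rows in $I$, and we now correct this. Condition on $\Omega_1$ and on the part of $\Omega_0$ in the columns $J$. This determines $I$, $J$ and $Y^{(2)}$, and does not change the distribution of $\Omega_0$ in the other columns. Suppose that Lemma~\ref{lem:golf}(a) and the norm bounds for $Y^{(2)}$ hold. Then the fixed vectors $z_i=-\one_{i\in I}(Y^{(2)}V)_i$ satisfy the hypotheses of Lemma~\ref{lem:rowcal} with forbidden set $J$, $\alpha\asymp\ell^{-1/4}$ and $\tau=1$.

We obtain $Y^{(3)}$, supported on $I\times J^c$, such that w.h.p.\ $(Y^{(3)}V)_i=-(Y^{(2)}V)_i$ for $i\in I$ and $Y^{(3)}$ obeys the two norm bounds in \eqref{eq:pass1}. In the same way we obtain $Y^{(4)}$, supported on $I^c\times J$, which cancels the effect of $Y^{(1)}$ on the columns in $J$.

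Let $N'=N-Y^{(1)}-Y^{(2)}-Y^{(3)}-Y^{(4)}$, and put $E=N'V$ and $F=(N')^TU$. For $i\in I$ we have $E_i=0$. For $i\notin I$ we have $E_i=a_i-(Y^{(2)}V)_i-(Y^{(4)}V)_i$. The matrix $F$ behaves in the same way. Thus, w.h.p.,
\begin{equation}\label{eq:resid}
\begin{gathered}
E_i=0\quad\forall i\in I,\qquad\qquad F_j=0\quad\forall j\in J,\\
\norm{N'}\lesssim\ell^{-1/4},\qquad\qquad\norm{E}_{2,\infty}+\norm{F}_{2,\infty}\lesssim\ell^{-1/4}\sqrt\theta .
\end{gathered}
\end{equation}

\medskip\noindent\emph{The smaller system.}
Now condition on $\Omega_1$ and on the part of $\Omega_0$ outside $I^c\times J^c$. This determines $N'$. Suppose that \eqref{eq:resid} and Lemma~\ref{lem:golf}(a) hold. Let $U_0$ be $U$ with the rows $I$ set to zero, and let $V_0$ be $V$ with the rows $J$ set to zero. Put $\hat U=U_0(U_0^TU_0)^{-1}$ and $\hat V=V_0(V_0^TV_0)^{-1}$, so that $U^T\hat U=\Id$ and $V^T\hat V=\Id$. Define
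\[
Z'=E\hat V^T+\hat UF^T-\hat U\,(U^TN'V)\,\hat V^T .
\]
Then $Z'V=E$ and $(Z')^TU=F$. By \eqref{eq:resid}, $Z'$ is supported on $I^c\times J^c$. The matrices $\hat U,\hat V$ have spectral norm at most $2$ and row norms at most $2\sqrt\theta$, so $\tnorm{Z'}\lesssim\ell^{-1/4}$. Moreover, $Z'$ lies in the tangent space of
\[
U_0(U_0^TU_0)^{-1/2}\qquad\text{and}\qquad V_0(V_0^TV_0)^{-1/2}.
\]
These are $\theta'$-frames for $\theta'=(1+\eps/6)\theta$, and $(\theta',p_0)$ is $\eps/4$-admissible.

Extend $\Omega_0\cap(I^c\times J^c)$ by fresh independent coins at the other positions. Under our conditioning, the result is a sample of rate $p_0$. Apply $\Cal(a)$ to it, with a suitable multiple of $Z'$ as the right-hand side. W.h.p.\ there is $Y'$ supported on this sample with
\[
Y'V_0=Z'V_0=E,\qquad(Y')^TU_0=(Z')^TU_0=F,\qquad\norm{Y'}\lesssim\ell^{a-1/4}.
\]
Let $Y^{(5)}$ be $Y'$ with the rows $I$ and the columns $J$ set to zero. It is supported on $\Omega_0$, and $\norm{Y^{(5)}}\le\norm{Y'}$. Because $E$ vanishes on $I$ and $F$ vanishes on $J$, we have $Y^{(5)}V=E$ and $(Y^{(5)})^TU=F$. In other words, $\cP_TY^{(5)}=\cP_TN'$. The matrix
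\[
Y=\cR_{\Omega_1}Z+\sum_{k=1}^5Y^{(k)}=Z-N'+Y^{(5)}
\]
is supported on $\Omega$ and satisfies $\cP_TY=Z$ and $\norm{Y-Z}\lesssim\ell^{a-1/4}$.
\end{proof}

\subsection{Setting dual variables using a theorem of alternatives}\label{sec:global}

We turn to Proposition~\ref{prop:base}. Any obstruction to solving $\cP_TY=E$ comes from the set
\[
\cK(\Omega)=\big\{D:\ \cP_\Omega D=0,\ \norm{\cP_{T^\perp}D}_*\le1\big\}.
\]

\begin{lemma}\label{lem:farkas}
Let $E\in T$, and suppose that $\ip{E,D}\le L$ for all $D\in\cK(\Omega)$. Then some $Y$ supported on $\Omega$ satisfies $\cP_TY=E$ and $\norm{Y}\le L+\norm{E}$.
\end{lemma}

\begin{proof}
Let $L'=L+\norm{E}$. If there is no such $Y$, then some $X\in T$ strictly separates $E$ from the compact convex set $\{\cP_TY:Y=\cP_\Omega Y,\ \norm{Y}\le L'\}$. By duality of the spectral and nuclear norms,
\[
\ip{E,X}>L'\max\{\ip{Y,X}:Y=\cP_\Omega Y,\ \norm{Y}\le1\}=L'\min\{\norm{W}_*:\cP_\Omega W=\cP_\Omega X\}.
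\]
Let $W$ attain the minimum and put $D=X-W$. Then $\cP_\Omega D=0$ and $\norm{\cP_{T^\perp}D}_*\le\norm{W}_*$. By scaling, $\ip{E,D}\le L\norm{W}_*$. Hence $\ip{E,X}=\ip{E,D}+\ip{E,W}\le L'\norm{W}_*$, a contradiction.
\end{proof}

The next lemma says that $\cK(\Omega)$ is small. For $s>0$ let
\[
\beta_s=\frac{\ell^4}{\sqrt{ps}} .
\]

\begin{lemma}\label{lem:cells}
W.h.p.\ the following two statements hold.
\begin{enumerate}
\item[(a)] Every $D\in\cK(\Omega)$ has $\norm{D}_F\lesssim p^{-1/2}$.
\item[(b)] For every integer $1\le s\le n$, the set $\cK(\Omega)$ can be partitioned into at most $\exp(Cs\ell^3)$ cells. Each cell has $O(s)$ \emph{exceptional} rows and columns. For any $D,D'$ in the cell, $D-D'$ has Frobenius norm $\lesssim\beta_s$ outside these rows and columns.
\end{enumerate}
\end{lemma}

We first show how this lemma gives the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:base}]
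Split $\Omega=\Omega_0\cup\Omega_1$ as in Observation~\ref{obs:adm}(c), and note that $p_0\asymp p$. Condition on an outcome of $\Omega_0$ for which Lemma~\ref{lem:cells} holds, and fix a representative of each cell. Let $N=Z-\cR_{\Omega_1}Z$ and
\[
E=\cP_TN=NVV^T+UU^TN(\Id-VV^T).
\]
Then $\norm{E}\le2\norm{N}$ and $\norm{E_i}\le\norm{(NV)_i}+\sqrt\theta\norm{N}$, and similarly for columns. So w.h.p.\ $\tnorm{E}\lesssim1$, by Lemma~\ref{lem:golf}(a). We claim that w.h.p.
\begin{equation}\label{eq:width}
\ip{E,D}\lesssim\ell^6\qquad\forall D\in\cK(\Omega_0).
\end{equation}
Given this, Lemma~\ref{lem:farkas} provides $Y_0$ supported on $\Omega_0$ with $\cP_TY_0=E$ and $\norm{Y_0}\lesssim\ell^6$. Then $Y=\cR_{\Omega_1}Z+Y_0$ is the required matrix.

\medskip\noindent\emph{A tail bound.}
Let $\mathcal A$ be the event that $\norm{X}_{\Omega_1}\le C\norm{X}_F$ for all $X\in T$. It holds w.h.p.\ by Lemma~\ref{lem:inj}. For a fixed matrix $H$ we have $\ip{E,H}=-\sum_{ij}\eta_{ij}Z_{ij}(\cP_TH)_{ij}$, where $\eta_{ij}$ refers to $\Omega_1$. On $\mathcal A$, \eqref{eq:entry} gives
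\[
\sum_{i,j}\Big(\frac{\delta_{ij}}{q^2}+\frac1q\Big)Z_{ij}^2(\cP_TH)_{ij}^2
\le\frac{9\theta^2}{q}\big(\norm{\cP_TH}_{\Omega_1}^2+\norm{H}_F^2\big)\lesssim\frac\theta\ell\norm{H}_F^2 .
\]
By Fact~\ref{fact:bt}, for every $x>0$,
\begin{equation}\label{eq:subg}
\Pr\Big[\mathcal A\ \text{ and }\ \ip{E,H}>C\sqrt{x\theta/\ell}\,\norm{H}_F\Big]\le e^{-x}.
\end{equation}

\medskip\noindent\emph{Chaining.}
Let $K=\lfloor\log_2n\rfloor$ and $D\in\cK(\Omega_0)$. For $0\le k\le K$, let $D^{(k)}$ be the representative of the cell of $D$ at scale $s=2^k$. Let $\cQ_k$ be the operator that sets to zero all the exceptional rows and columns of the cells of $D$ at scales $1,2,4,\dots,2^k$. Put $D^{(-1)}=0$, $\cQ_{-1}=\Id$ and $\cQ_{K+1}=0$. By Lemma~\ref{lem:cells},
\[
\norm{\cQ_k(D-D^{(k)})}_F\lesssim\beta_{2^k}\qquad\text{for }-1\le k\le K .
\]
Summation by parts gives
\[
D=\sum_{k=0}^{K+1}(\cQ_{k-1}-\cQ_k)\big(D-D^{(k-1)}\big)+\sum_{k=0}^{K}\cQ_k\big(D^{(k)}-D^{(k-1)}\big).
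\]
The $k$th term of either sum has Frobenius norm $\lesssim\beta_{2^k}$.

The $k$th term of the first sum is supported on $O(2^k)$ rows and columns. This holds for $k=K+1$ too, since $n\le2^{K+1}$. As $\tnorm{E}\lesssim1$, its inner product with $E$ is $\lesssim\sqrt{2^k\theta}\,\beta_{2^k}\lesssim\ell^{7/2}$.

The $k$th term of the second sum is determined by the cells of $D$ at the scales $1,2,4,\dots,2^k$. So it takes at most $\exp(C2^k\ell^3)$ values as $D$ varies, and these values do not depend on $\Omega_1$. Use \eqref{eq:subg} with $x=(C+1)2^k\ell^3$, and take a union bound over the values and over $k$. W.h.p.\ all these terms have inner product $\lesssim\sqrt{2^k\ell^2\theta}\,\beta_{2^k}\lesssim\ell^{9/2}$ with $E$. There are $O(\ell)$ terms in total, so \eqref{eq:width} follows.
\end{proof}

The rest of this subsection proves Lemma~\ref{lem:cells}. The proof takes a union bound over many tangent spaces, and the failure probability in Lemma~\ref{lem:inj} is too large for that. It drops quickly if we allow a few small eigenvalues.

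\begin{lemma}\label{lem:thr}
There is $c_0=c_0(\eps)>0$ such that $\Pr[\rank_{<c_0}(\cG)>x]\le e^{-x}$ for all $x\ge1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inj}, we can choose $c_0$ so that $\cG\succeq2c_0\Id$ with probability at least $1/2$. Let
\[
g=\max\big\{\ip{H,2c_0\Id-\cG}:H\succeq0,\ \norm{H}_F\le1\big\}=\Big(\sum_k\big(2c_0-\lambda_k(\cG)\big)_+^2\Big)^{1/2},
\]
where $H$ ranges over symmetric operators on $T$. Let $H$ attain the maximum. If we replace $\delta_{ij}$ by an independent copy $\delta'_{ij}$, then $g$ decreases by at most $\delta'_{ij}\ip{t_{ij},Ht_{ij}}/p$. So the quantity $V_+$ of Fact~\ref{fact:blm} satisfies
\[
V_+\le\frac1p\sum_{i,j}\ip{t_{ij},Ht_{ij}}^2\le\frac{2\theta}p\sum_{i,j}\norm{Ht_{ij}}^2\le\frac{2\theta}{p}=:v\lesssim\frac1\ell .
\]
Since $\operatorname{Var}g\le v$ and $\Pr[g=0]\ge1/2$, we have $\E g\le\sqrt{2v}\le c_0/2$. If $\rank_{<c_0}(\cG)>x$, then $g>c_0\sqrt x$. By Fact~\ref{fact:blm}, this has probability at most $\exp(-c_0^2x/(16v))\le e^{-x}$.
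\end{proof}

Deleting rows of a frame can make the other rows coherent. We repair this by lowering the weights of a few more rows.

\begin{lemma}\label{lem:reweight}
Let $\theta'=(1+\eps/3)\theta$. One can assign to each $I\subseteq[n]$ a vector $\omega^I\in[0,1]^n$ such that, with $\Lambda_I=\diag(\omega^I)^{1/2}$:
\begin{enumerate}
\item[(a)] $\omega^I$ vanishes on $I$, and $\omega^{I'}\le\omega^I$ whenever $I'\supseteq I$;
\item[(b)] at most $(1+3/\eps)|I|$ coordinates of $\omega^I$ are less than $1$;
\item[(c)] any orthonormal basis $U^I$ of the column space of $\Lambda_IU$ is a $\theta'$-frame.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma(\omega)=\sum_i\omega_iu_iu_i^T$. Call $\omega\in[0,1]^n$ \emph{good} if $\omega_iu_iu_i^T\preceq\theta'\,\Gamma(\omega)$ for all $i$. This says that $y_i^2\le\theta'\norm{y}^2$ for all $y$ in the column space of $\diag(\omega)^{1/2}U$, which is (c).

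The good vectors form a compact set that contains $0$ and is closed under coordinatewise maxima. So for each $\kappa\in[0,1]$ there is a largest good vector $\omega(\kappa)$ among those that are at most $\kappa$ on $I$. Define $\omega^I=\omega(0)$. Then (a) and (c) hold.

For (b), first take $\kappa>0$ and write $\omega=\omega(\kappa)$. The constant vector $\kappa\one$ is good, so $\kappa\Id\preceq\Gamma(\omega)\preceq\Id$. Let $l_i=\omega_iu_i^T\Gamma(\omega)^{-1}u_i$, so that $l_i\le\theta'$. Let $S=\{i\notin I:\omega_i<1\}$. For $i\in S$ we have $l_i=\theta'$, since otherwise we could increase $\omega_i$ slightly. For $i\notin I\cup S$ we have $l_i\ge\norm{u_i}^2$. Both $\sum_il_i$ and $\sum_i\norm{u_i}^2$ equal the number of columns of $U$. Therefore
\[
\theta'|S|\le\sum_{i\in I\cup S}l_i\le\sum_{i\in I\cup S}\norm{u_i}^2\le\theta(|I|+|S|),
\]
and $|S|\le3|I|/\eps$. As $\kappa\downarrow0$, the vectors $\omega(\kappa)$ decrease to a good vector that vanishes on $I$ and satisfies (b). The vector $\omega^I$ is at least this limit, so it satisfies (b) too.
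\end{proof}

\begin{lemma}\label{lem:flatten}
Let $A$ be a matrix with $n$ rows and $\norm{A}_F\le1$, and let $s\ge1$. There is a set $I$ with $|I|<s$ such that $\tilde A=(\Id-U^I(U^I)^T)\Lambda_IA$ satisfies $\norm{\tilde A}_F\le1$ and $\norm{\tilde A}_{2,\infty}^2\le1/s$.
\end{lemma}

\begin{proof}
For any $I$, the matrix $\tilde A$ is the residual of a least squares problem:
\[
f(I):=\norm{\tilde A}_F^2=\min_X\sum_i\omega_i^I\norm{A_i-X^Tu_i}^2\le1 .
\]
At the minimizer, the $i$th summand is $\norm{\tilde A_i}^2$. Suppose that it exceeds $1/s$. Using the same $X$ and Lemma~\ref{lem:reweight}(a), we get $f(I\cup\{i\})<f(I)-1/s$. Start from $I=\emptyset$ and keep adding such rows. The process stops after fewer than $s$ steps.
\end{proof}

This lemma leads us to the class
\[
\cW_s=\big\{AB^T:\ \norm{A}_F,\norm{B}_F\le1,\ \ \norm{A}_{2,\infty}^2,\norm{B}_{2,\infty}^2\le1/s\big\},
\]
where $A$ and $B$ have $n$ rows and any number of columns. Its members have entries of absolute value at most $1/s$. By concatenating factors, we see that $(W-W')/2\in\cW_s$ for all $W,W'\in\cW_s$.

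\begin{lemma}\label{lem:net}
Let $1\le s\le n$ and $n^{-3}\le\gamma\le1/s$. There is a set of at most $\exp(C\ell^4/(s\gamma^2))$ matrices such that every $W\in\cW_s$ is within $\gamma$ of one of them in $\norm{\cdot}_\infty$.
\end{lemma}

This is a routine use of dimension reduction, and the proof is in Appendix~\ref{app:net}. Next we bound the correlation that sampling creates between a matrix and the space $T$. Define the seminorm
\[
\cN(W)=\big\lVert(2\Id+\cG)^{-1/2}\,\cP_T(\cR_\Omega W-W)\big\rVert_F .
\]
Normalizing by $2\Id+\cG$ means that we need no upper bound on $\cG$.

\begin{lemma}\label{lem:selfnorm}
Let $W$ be a fixed matrix with $\norm{W}_\infty\le\gamma$, and let $x>0$. With probability at least $1-2e^{-x}$,
\[
\norm{W}_F^2\le2\norm{W}_\Omega^2+\frac{2x\gamma^2}p\qquad\text{and}\qquad
\cN(W)^2\lesssim\frac{\norm{W}_\Omega^2}{\ell}+\frac{x\gamma^2}p .
\]
\end{lemma}

\begin{proof}
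Let $\kappa=p/\gamma^2$. Since $1-e^{-y}\ge y/2$ on $[0,1]$, we have $\E\exp(-\kappa\norm{W}_\Omega^2)\le\exp(-\kappa\norm{W}_F^2/2)$. By Markov's inequality, the first bound fails with probability at most $e^{-x}$.

For the second bound, let
\[
S=\sum_{i,j}\eta_{ij}W_{ij}t_{ij}=\cP_T(\cR_\Omega W-W),\qquad
\cV=\sum_{i,j}\Big(\frac{\delta_{ij}}{p^2}+\frac1p\Big)W_{ij}^2\,t_{ij}t_{ij}^T .
\]
Fact~\ref{fact:bt} gives $\E\exp(\ip{y,S}-\ip{y,\cV y}/2)\le1$ for every $y\in T$. We average this over a centered Gaussian vector $y\in T$ with covariance $\kappa\Id$, and get
\[
\E\Big[\det(\Id+\kappa\cV)^{-1/2}\exp\Big(\frac\kappa2\ip{S,(\Id+\kappa\cV)^{-1}S}\Big)\Big]\le1 .
\]
We have $\kappa\cV\preceq\cG+\Id$ and $\log\det(\Id+\kappa\cV)\le\kappa\tr\cV$. So, with probability at least $1-e^{-x}$,
\[
\cN(W)^2\le\tr\cV+\frac{2x}{\kappa}\le\frac{2\theta}p\big(\norm{W}_\Omega^2+\norm{W}_F^2\big)+\frac{2x\gamma^2}p .
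\]
Now substitute the first bound and use $\theta/p\lesssim1/\ell$.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $1\le s\le n$. With probability at least $1-e^{-s\ell^2}$, every $W\in\cW_s$ satisfies
\[
\norm{W}_F\lesssim\norm{W}_\Omega+\beta_s\qquad\text{and}\qquad
\cN(W)\lesssim\frac{\norm{W}_\Omega}{\sqrt{\log\ell}}+\beta_s .
\]
\end{lemma}

\begin{proof}
Let $\gamma_k=\ell^{-k}/s$, and let $K$ be the first index with $\gamma_K\le n^{-2}$. Then $\gamma_K\ge n^{-3}$ and $1\le K\lesssim\ell/\log\ell$. We take the ratio between scales to be $\ell$ so that $K=o(\ell)$.

Given $W\in\cW_s$ and $1\le k\le K$, take its approximation at accuracy $\gamma_k$ from Lemma~\ref{lem:net}, and replace each entry $y$ by $\operatorname{sign}(y)(|y|-2\gamma_k)_+$. Call the result $P^{(k)}$, and let $P^{(0)}=0$. Every nonzero entry of $P^{(k)}$ has the sign of the same entry of $W$, and for all $0\le k\le K$,
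\begin{equation}\label{eq:soft}
(|W_{ij}|-3\gamma_k)_+\le|P^{(k)}_{ij}|\le(|W_{ij}|-\gamma_k)_+ .
\end{equation}
Put $W^{(k)}=P^{(k)}-P^{(k-1)}$. Since $\gamma_{k-1}\ge3\gamma_k$, the numbers $|P^{(k)}_{ij}|$ are nondecreasing in $k$. Hence $\norm{W^{(k)}}_\infty\le3\gamma_{k-1}$ and $\sum_k|W^{(k)}_{ij}|\le|W_{ij}|$. We claim that
\begin{equation}\label{eq:squares}
\sum_{k=1}^K\big(W^{(k)}_{ij}\big)^2\ \le\ W_{ij}^2\ \le\ 8\sum_{k=1}^K\big(W^{(k)}_{ij}\big)^2+36n^{-4}.
\end{equation}
The first inequality is now clear. The second is clear if $|W_{ij}|<6\gamma_K$. Otherwise let $k\ge1$ be the first index with $|W_{ij}|\ge6\gamma_k$. By \eqref{eq:soft}, $|P^{(k)}_{ij}|\ge|W_{ij}|/2$. If $k\ge2$, then $|W_{ij}|<6\gamma_{k-1}\le\gamma_{k-2}$, so $P^{(k-2)}_{ij}=0$. Thus $P^{(k)}_{ij}$ is the sum of at most two increments, and \eqref{eq:squares} follows.

As $W$ varies, $W^{(k)}$ takes at most $\exp(2C\ell^4/(s\gamma_k^2))$ values, where we may assume $C\ge1$. Apply Lemma~\ref{lem:selfnorm} to each value, with $\gamma=3\gamma_{k-1}$ and $x=3C\ell^4/(s\gamma_k^2)$. The total failure probability is at most $2Ke^{-s\ell^4}\le e^{-s\ell^2}$, and in each application $x\gamma^2/p\lesssim\ell^6/(ps)$. By \eqref{eq:squares},
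\[
\norm{W}_F^2\lesssim\sum_k\norm{W^{(k)}}_\Omega^2+\frac{K\ell^6}{ps}+\frac1{n^2}\lesssim\norm{W}_\Omega^2+\beta_s^2 .
\]
The entries of $W-P^{(K)}$ are at most $3n^{-2}$ in absolute value, and $np\gtrsim\ell$. So $\cN(W-P^{(K)})\le3/(np)\lesssim\beta_s$. The triangle inequality, Cauchy--Schwarz and \eqref{eq:squares} give
\[
\cN(W)\lesssim\sum_k\Big(\frac{\norm{W^{(k)}}_\Omega}{\sqrt\ell}+\frac{\ell^3}{\sqrt{ps}}\Big)+\beta_s
\lesssim\sqrt{\frac K\ell}\,\norm{W}_\Omega+\beta_s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cells}]
For $D\in\cK(\Omega)$, Lemma~\ref{lem:inj} gives
\[
\norm{\cP_TD}_F\lesssim\norm{\cP_TD}_\Omega=\norm{\cP_{T^\perp}D}_\Omega\le p^{-1/2}.
\]
This proves (a). In particular $\norm{D}_F\le n$.

For (b), let $\Lambda_I,U^I$ be given by Lemma~\ref{lem:reweight} for $U$, and let $\Lambda'_J,V^J$ be the same objects for $V$. Let $T^{I,J}=T(U^I,V^J)$, with sampling operator $\cG^{I,J}$. These spaces do not depend on $\Omega$, and $(\theta',p)$ is $\eps/2$-admissible. For each $s$ there are at most $(n+1)^{2s}$ pairs with $|I|,|J|<s$. By Lemmas~\ref{lem:thr} and~\ref{lem:uniform} and a union bound, w.h.p.\ the following holds for all $s$ and all such pairs: $\rank_{<c_0}(\cG^{I,J})\le s\ell^2$, and the conclusion of Lemma~\ref{lem:uniform} holds for $T^{I,J}$.

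\medskip\noindent\emph{The cells.}
Fix $s$. Let $\Pi^{I,J}$ be the orthogonal projection onto the span of the eigenvectors of $\cG^{I,J}$ with eigenvalue below $c_0$. Fix a $(1/n)$-net, of size at most $(3n^2)^{s\ell^2}$, for the ball of radius $n$ in its range.

Given $D\in\cK(\Omega)$, use the singular value decomposition to write $\cP_{T^\perp}D=AB^T$ with $\norm{A}_F,\norm{B}_F\le1$. Apply Lemma~\ref{lem:flatten} to $A$ and $U$ to get $I$, and to $B$ and $V$ to get $J$. Put $\tilde D=\Lambda_ID\Lambda'_J$. The map $X\mapsto\Lambda_IX\Lambda'_J$ sends $T$ into $T^{I,J}$. So the component of $\tilde D$ orthogonal to $T^{I,J}$ is $\tilde A\tilde B^T$, which lies in $\cW_s$. Also $\cP_\Omega\tilde D=0$.

We label $D$ by the pair $(I,J)$ and by a net point closest to $\Pi^{I,J}\tilde D$. A cell is the set of all matrices with a given label, so there are at most $\exp(Cs\ell^3)$ cells. The exceptional rows and columns are those of weight less than $1$. There are $O(s)$ of them by Lemma~\ref{lem:reweight}(b), and $\tilde D$ agrees with $D$ outside them.

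\medskip\noindent\emph{The diameter of a cell.}
Let $D,D'$ have the same label. Write $(\tilde D-\tilde D')/2=W+X$, with $X\in T^{I,J}$ and $W\perp T^{I,J}$. Then
\[
W\in\cW_s,\qquad\cP_\Omega W=-\cP_\Omega X,\qquad\norm{\Pi^{I,J}X}_F\le1/n .
\]
Let $y=\norm{W}_\Omega=\norm{X}_\Omega$. Expanding $X$ in the eigenvectors of $\cG^{I,J}$ gives $\norm{X}_F^2\le y^2/c_0+n^{-2}$. Let $\cN$ be the seminorm for $T^{I,J}$. Since $\ip{W,X}=0$, Cauchy--Schwarz and Lemma~\ref{lem:uniform} give
\[
y^2=-\ip{\cR_\Omega W-W,X}\le\cN(W)\sqrt{2\norm{X}_F^2+y^2}
\lesssim\Big(\frac y{\sqrt{\log\ell}}+\beta_s\Big)\Big(y+\frac1n\Big).
\]
Since $1/n\le\beta_s$ and $n$ is large, this forces $y\lesssim\beta_s$. Then $\norm{X}_F\lesssim\beta_s$, and Lemma~\ref{lem:uniform} gives $\norm{W}_F\lesssim\beta_s$. Hence $\norm{\tilde D-\tilde D'}_F\lesssim\beta_s$.
\end{proof}

\subsection{Action of Adversary}

\begin{lemma}\label{lem:adv}
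If $M$ is the unique completion of minimum nuclear norm for $\Omega$, then the same holds for every $\Omega'\supseteq\Omega$.
\end{lemma}

\begin{proof}
The feasible set for $\Omega'$ contains $M$ and is a subset of the feasible set for $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Pad $M$ with zero columns to size $n\times n$, and extend $\Omega$ to the new columns at the same rate. A completion of the original instance, padded with zeros, is a completion of the new instance with the same nuclear norm. So it suffices to treat the new instance. Its singular vectors $U,V$ are $\theta$-frames for $\theta=\mu r/m\ge1/n$.

By \eqref{eq:pstar}, $h(p^\star)=\theta\log(nr)$. Since $p^\star\le1/(1+\eps)$, we have $\theta\ell\le\log(1+1/\eps)\le1/\eps$. Since $h$ is convex and $h(0)=0$, we have $h(p)\ge(1+\eps)\theta\log(nr)$. By Lemma~\ref{lem:adv}, we may lower $p$ until equality holds. Then $(\theta,p)$ is $\eps$-admissible.

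By Lemma~\ref{lem:inj}, w.h.p.\ $\cP_\Omega$ is injective on $T$. By Corollary~\ref{cor:cal} with $Z=UV^T$, w.h.p.\ some $Y$ supported on $\Omega$ has $\cP_TY=UV^T$ and $\norm{Y-UV^T}\le C\ell^{-1/4}<1$. Fact~\ref{fact:opt} shows that $M$ is the unique minimizer for $\Omega$. Lemma~\ref{lem:adv} extends this to all $\Omega'\supseteq\Omega$.
\end{proof}

\section{Impossibility of exact recovery below the threshold}\label{sec:lower}

\begin{theorem}[Formal version of Theorem~\ref{thm:lower-informal}]\label{thm:lower}
Let $\eps\in(0,1)$ and $p\le(1-\eps)p^\star$. There is a distribution on $\cM(n,m,r,\mu)$ with the following property. If $M$ is drawn from it and $\Omega$ is an independent sample of rate $p$, then every randomized algorithm that receives $(\Omega,\cP_\Omega M)$ outputs $M$ with probability at most $\exp(-\eps(nr)^\eps/6)$.
\end{theorem}

In the hard instance, the right singular space is spanned by indicators of disjoint blocks. The left factor hides one random sign for each pair of a row and a block.

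\begin{proof}
Let $\theta=\mu r/m\le1$, $b=\lceil1/\theta\rceil$ and $k=\max\{1,\lfloor r/2\rfloor\}$, so that $k\ge r/3$. We have $kb\le m$. Indeed, if $r=1$ then $b=\lceil m/\mu\rceil\le m$, and if $r\ge2$ then $b\le2/\theta\le2m/r$. Choose $k$ disjoint blocks of $b$ columns each. Let the columns of $V\in\R^{m\times k}$ be their normalized indicator vectors. The rows of $V$ have squared norm at most $1/b\le\mu r/m$.

Let $\Xi$ be uniform in $\{\pm1\}^{n\times k}$. If $r=1$, let $X=\Xi$. If $r\ge2$, take $X_0\in\R^{n\times k}$ with orthonormal columns and with all squared row norms equal to $k/n$, which exists by the Schur--Horn theorem, and let $X=X_0+\zeta\Xi$ for a small $\zeta>0$. In both cases, for every $\Xi$, the matrix $X$ has rank $k$, and the projection onto its column space has diagonal entries at most $r/n$. For $r\ge2$ this follows by continuity, since $k<r$. Hence $M=XV^T$ lies in $\cM(n,m,r,\mu)$, and different $\Xi$ give different $M$.

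Call a pair $(i,a)\in[n]\times[k]$ \emph{missed} if $\Omega$ contains no position in row $i$ and block $a$. Pairs are missed independently, each with probability $\pi=(1-p)^b$. We have $1-p\ge\eps$, and convexity gives $h(p)\le(1-\eps)\theta\log(nr)$. Therefore
\[
\pi\ge(1-p)\,(1-p)^{1/\theta}\ge\eps\,(nr)^{-(1-\eps)} .
\]
Given the input of the algorithm, the signs $\Xi_{ia}$ of the missed pairs are independent and uniform. If $Q$ is the number of missed pairs, the success probability is at most
\[
\E\,2^{-Q}=(1-\pi/2)^{nk}\le\exp\big(-\eps(nr)^\eps/6\big).\qedhere
\]
\end{proof}

If $\mu>1$ and $rb\le m$ (for example, if $\mu\ge2$), the same proof works with $k=r$. The hard instances then have rank exactly $r$.

\appendix
\section{Omitted proofs}

\subsection{Proof of Fact~\ref{fact:opt}}\label{app:opt}
Let $D\ne0$ vanish on $\Omega$. By injectivity, $\cP_{T^\perp}D\ne0$. Choose $W\in T^\perp$ with $\norm{W}=1$ and $\ip{W,D}=\norm{\cP_{T^\perp}D}_*$. Then $\norm{UV^T+W}\le1$, $\ip{Y,D}=0$ and $Y-UV^T\in T^\perp$. Hence
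\begin{align*}
\norm{M+D}_*&\ge\ip{UV^T+W,M+D}=\norm{M}_*+\ip{W-(Y-UV^T),D}\\
&\ge\norm{M}_*+\big(1-\norm{Y-UV^T}\big)\norm{\cP_{T^\perp}D}_*>\norm{M}_* .
\end{align*}

\subsection{Proof of Lemma~\ref{lem:net}}\label{app:net}
We use the Johnson--Lindenstrauss lemma \cite{JL84} in the following form. For $0<\alpha\le1$, any $2n$ vectors of norm at most $1$ can be mapped to vectors of norm at most $2$ in dimension $O(\ell/\alpha^2)$, changing every inner product by at most $\alpha$.

Let $W=AB^T\in\cW_s$. For $a,b\in\{s,2s,4s,\dots\}$, let
\[
I_a=\Big\{i:\frac1{2a}<\norm{A_i}^2\le\frac1a\Big\},\qquad
J_b=\Big\{j:\frac1{2b}<\norm{B_j}^2\le\frac1b\Big\}.
\]
Then $|I_a|\le2a$ and $|J_b|\le2b$. The entries of $W$ on $I_a\times J_b$ are at most $1/\sqrt{ab}$ in absolute value, and $W$ vanishes outside these blocks. We approximate $W$ by zero except on the blocks with $\gamma^2ab<1$. Since $\gamma\ge n^{-3}$, there are $O(\ell^2)$ such blocks.

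For one of them, put $\alpha=\gamma\sqrt{ab}/2$. Map the vectors $\sqrt a\,A_i$ ($i\in I_a$) and $\sqrt b\,B_j$ ($j\in J_b$) to dimension $d=O(\ell/\alpha^2)=O(\ell n^6)$, and round all coordinates to multiples of $n^{-8}$. The rounding changes inner products by $O(\sqrt d\,n^{-8})\le\alpha$. So the rounded vectors determine the entries of the block up to $2\alpha/\sqrt{ab}=\gamma$. The sets $I_a,J_b$ and the rounded vectors can be written with
\[
O\big((a+b)\,d\,\ell\big)=O\Big(\frac{\ell^2(a+b)}{\gamma^2ab}\Big)=O\Big(\frac{\ell^2}{s\gamma^2}\Big)
\]
bits. Summing over the blocks proves the lemma.

\section{Standard concentration inequalities}\label{app:conc}

\begin{fact}[{\cite[Lemma 3.4 and Corollary 5.2]{Tro12}}]\label{fact:tropp}
Let $X_1,X_2,\dots$ be finitely many independent bounded random symmetric $d\times d$ matrices.
\begin{enumerate}
\item[(a)] $\E\tr\exp(\sum_iX_i)\le\tr\exp(\sum_i\log\E e^{X_i})$.
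\item[(b)] If $0\preceq X_i\preceq b\,\Id$ and $\norm{\sum_i\E X_i}\le\nu$, then $\Pr[\norm{\sum_iX_i}\ge x]\le d\,(e\nu/x)^{x/b}$ for all $x\ge\nu$.
\end{enumerate}
\end{fact}

\begin{fact}[{Bennett's inequality for vectors, \cite[Theorem 3.4]{Pin94}}]\label{fact:pinelis}
Let $\xi_i$ be independent centered random vectors in a Euclidean space, with $\norm{\xi_i}\le b$ and $\sum_i\E\norm{\xi_i}^2\le\sigma^2$. For all $x>0$,
\[
\Pr\Big[\Big\lVert\sum_i\xi_i\Big\rVert\ge x\Big]\le2\min\Big\{\exp\Big(-\frac{x^2}{2\sigma^2+2bx/3}\Big),\ \Big(\frac{e\sigma^2}{bx}\Big)^{x/b}\Big\}.
\]
\end{fact}

\begin{fact}[{\cite[Corollary 3.12 and Remark 3.13]{BvH16}, for the symmetric dilation}]\label{fact:bvh}
Let $X$ be an $n\times n$ matrix with independent centered entries bounded by $b$. Suppose that the variances in each row and each column add up to at most $\sigma^2$. For an absolute constant $C$ and all $x>0$,
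\[
\Pr\big[\norm{X}\ge C\sigma+x\big]\le2n\exp\big(-x^2/(Cb^2)\big).
\]
\end{fact}

\begin{fact}[{Efron--Stein inequality and \cite[Corollary 3]{BLM03}}]\label{fact:blm}
Let $g$ be a function of finitely many independent random variables. Let $g^{(k)}$ be its value when the $k$th variable is replaced by an independent copy, and let $V_+=\sum_k\E'(g-g^{(k)})_+^2$, where $\E'$ averages over the copies. If $V_+\le v$ almost surely, then $\operatorname{Var}g\le v$, and $\Pr[g>\E g+x]\le\exp(-x^2/(4v))$ for all $x>0$.
\end{fact}

\begin{fact}[see \cite{BT08}]\label{fact:bt}
For a sample of rate $p$ and fixed real numbers $z_{ij}$, let $S=\sum_{ij}\eta_{ij}z_{ij}$ and $Q=\sum_{ij}(\delta_{ij}/p^2+1/p)z_{ij}^2$. Then $\E\exp(S-Q/2)\le1$. Consequently, $\Pr[S>\sqrt{2vx}\text{ and }Q\le v]\le e^{-x}$ for all $v,x>0$.
\end{fact}

\begin{proof}
For all real $y$ we have $e^{y-y^2/2}\le1+y+y^2/2$. So a centered variable $\xi$ satisfies $\E\exp(\xi-\xi^2/2-\E\xi^2/2)\le1$. Apply this to each $\xi=\eta_{ij}z_{ij}$, and use independence and $\eta_{ij}^2+\E\eta_{ij}^2\le\delta_{ij}/p^2+1/p$. For the tail bound, multiply all the $z_{ij}$ by $\sqrt{2x/v}$ and apply Markov's inequality.
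\end{proof}

\end{document}
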